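\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}_\Sigma}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathbb E}
\newcommand{\ES}{\mathbb E_\Sigma}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\title[Sharp isoperimetry on the classical groups]{Sharp asymptotic isoperimetric inequality on the classical compact groups}
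\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the isoperimetric profile of $\SO(N)$, $\SU(N)$ and $\Sp(N/2)$ to leading order. Uniformly for $|z|=o(N)$, the least perimeter of a set of Haar measure $\Phi(z)$ is
\[
 (1+o(1))\sqrt\lambda\,\varphi(z).
\]
Here $\lambda$ is the first eigenvalue of the Laplacian, and $\Phi,\varphi$ are the Gaussian distribution function and density. Ricci curvature gives only $\lambda/2$ in place of $\lambda$. Level sets of the trace are asymptotically optimal, and we obtain the sharp exponent in the Gromov--Milman concentration inequality. For sets of arbitrary measure, and for the logarithmic Sobolev inequality, we raise the constant from $\lambda/2$ to $0.85\lambda-O(1)$. The proof uses a Bochner identity on isoperimetric hypersurfaces and a fourth-order estimate for their matrix-valued normal.
\end{abstract}

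\maketitle

\section{Introduction and main results}

In~\cite{GM83}, Gromov and Milman derived concentration of measure on the orthogonal groups from the L\'evy--Gromov isoperimetric inequality. On a closed manifold $G$ with Ricci curvature $\kappa>0$ and normalized volume $\mu$, the Gaussian form of that inequality~\cite{BL96} is
\begin{equation}\label{eq:LG}
 I_G(\Phi(z))\ge\sqrt\kappa\,\varphi(z),\qquad
 I_G(v)=\inf\{\Per(A):\mu(A)=v\}.
\end{equation}
The perimeter is divided by the total volume, and $\varphi=\Phi'$ is the standard Gaussian density.

Let $N\ge6$ and let $G\subset \mathrm U(N)$ be one of the following groups, with the metric induced by $\langle X,Y\rangle=\re\tr(X^*Y)$. We write $\lambda$ for the first nonzero eigenvalue of the Laplacian.
\[
\begin{array}{c|ccc}
 G&\SO(N)&\SU(N)&\Sp(N/2)\\ \hline
 \lambda&(N-1)/2&N-1/N&(N+1)/2\\
 \kappa&(N-2)/4&N/2&(N+2)/4
\end{array}
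\]
On a sphere of large dimension $\kappa$ and $\lambda$ agree to leading order, and \eqref{eq:LG} is asymptotically sharp. On these groups they differ by a factor of two. This leaves the leading constant undetermined in the isoperimetric inequality, and in the concentration inequalities that follow from it. We show that the correct constant is $\lambda$. Throughout, $C$ and $c$ are positive universal constants that may change from line to line.

\begin{theorem}\label{thm:main}
Let $G$ be $\SO(N)$, $\SU(N)$ or $\Sp(N/2)$. For every $z\in\mathbb R$,
\begin{equation}\label{eq:lower}
 I_G(\Phi(z))\ge\Bigl(1-C\,\frac{N+z^2}{N^2}\Bigr)\sqrt\lambda\,\varphi(z).
\end{equation}
If $|z|+\sqrt{\log N}\le N/C$, then also
\begin{equation}\label{eq:upper}
 I_G(\Phi(z))\le\Bigl(1+C\,\frac{|z|+\sqrt{\log N}}{N}\Bigr)\sqrt\lambda\,\varphi(z).
\end{equation}
\end{theorem}

Thus $I_G(v)$ is asymptotic to $\sqrt\lambda$ times the Gaussian profile $I_\gamma=\varphi\circ\Phi^{-1}$ whenever $\min(v,1-v)\ge e^{-o(N^2)}$. The upper bound comes from the sets $\{\re\tr U>s\}$. Some restriction on the volume is necessary, since comparison with the sphere shows that $I_G(\Phi(z))/(\sqrt\lambda\varphi(z))\to\infty$ when $|z|/N\to\infty$. For unrestricted volumes we have the following bound.

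\begin{theorem}\label{thm:uniform}
Put $K=0.85\lambda-C$. If $K>0$, then $I_G\ge\sqrt K\,I_\gamma$ on $[0,1]$. Consequently, every smooth probability density $f>0$ on $G$ satisfies
\begin{equation}\label{eq:LSI}
 \int_Gf\log f\dd\mu\le\frac1{2K}\int_G\frac{|\nabla f|^2}{f}\dd\mu .
\end{equation}
\end{theorem}

The Bakry--\'Emery criterion~\cite{BE85}, including its dimensional refinement, gives \eqref{eq:LSI} with $K=\lambda/2+O(1)$; see Rothaus~\cite{Rot86} and Meckes~\cite[Chapter~5]{Mec19}. Linearization shows that $K$ cannot exceed $\lambda$. To our knowledge, no leading constant above $\lambda/2$ was known in either \eqref{eq:LG} or \eqref{eq:LSI}. Isoperimetric regions are known exactly in $\SU(2)=S^3$ and in $\SO(3)=\mathbb{RP}^3$~\cite{RR92}. Shioya and Takatsu~\cite{ST18} found Gaussian limits for Stiefel manifolds of frames that are short relative to the dimension, a regime that excludes the groups.

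We do not identify the exact minimizers or the profile at volumes $e^{-cN^2}$, and we do not claim that $0.85$ is optimal. The group $\mathrm U(N)$ is left out because \eqref{eq:lower} is false there. It has $\lambda=N$, while $\{0<\arg\det U<\pi\}$ has measure $1/2$ and perimeter $\sqrt N/\pi<\sqrt N\varphi(0)$.

Our method is adapted from Gao and Zhao~\cite{GZ26}, who close the gap between $\kappa$ and $\lambda$ for matrix-valued functions on spheres. They apply the divergence theorem twice, once for a Bochner identity and once for a cubic field that trades the mixed term for a quartic one. They then separate the trace of the Hessian, complete a square, and control the remainder by a fourth-order tensor estimate that survives noncommutativity. The scalar prototype goes back to~\cite{BV91}.

We carry out these steps on an isoperimetric hypersurface $\Sigma\subset G$, where noncommutativity enters because the unit normal $\nu$ is a matrix. The quartic term is $\tr\nu^4$, and Lemma~\ref{lem:tensor} takes the place of the entropy convexity used in~\cite{GZ26}. We also contract the Bochner identity with the full curvature tensor, an idea due to Matsushima~\cite{Mat62} and developed in~\cite{MSY93}. The outcome, in Theorem~\ref{thm:curvature}, is
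\begin{equation}\label{eq:intro}
 \kappa+\frac1{|\Sigma|}\int_\Sigma|H|^2\ge\lambda-C-\frac{4h^2}{\dim G},
\end{equation}
where $H$ is the shape operator and $h=\tr H$. The usual argument discards $|H|^2$. Here that term supplies the missing half of $\lambda$.

Section~\ref{sec:tensor} contains the algebraic estimates. Section~\ref{sec:bochner} proves \eqref{eq:intro} and both theorems. Section~\ref{sec:applications} derives sharp concentration, the Cheeger constant and the observable diameter.

\section{Casimir identities and tensor estimates}\label{sec:tensor}

Let $\g$ be the Lie algebra of $G$, let $e_1,\dots,e_D$ be an orthonormal basis, and let $\Pi$ be the orthogonal projection of $M_N(\mathbb C)$ onto $\g$. We use $|\cdot|$ for Hilbert--Schmidt norms, both of matrices and of operators on $\g$. For a matrix $B$, put $B^\circ=B-(\tr B/N)I$.

Set $\theta=-1/2,\ 1/N,\ 1/2$ for $\SO$, $\SU$, $\Sp$, respectively. The standard completeness relations state that, for $Y\in M_N(\mathbb C)$,
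\begin{equation}\label{eq:fierz}
 \sum_ie_iYe_i=
 \begin{cases}
  -(\tr Y)I+\theta Y,&G=\SU(N),\\
  -\frac12(\tr Y)I-\theta Y^\dagger,&G=\SO(N),\ \Sp(N/2).
 \end{cases}
\end{equation}
Here $Y^\dagger=Y^\top$ for $\SO$, and $Y^\dagger=\Omega Y^\top\Omega^{-1}$ for $\Sp$, with $\Omega$ the standard symplectic matrix. In these two cases $\g$ consists of the anti-Hermitian $X$ with $X^\dagger=-X$. It follows that, for $X\in\g$,
\begin{equation}\label{eq:casimir}
 \sum_ie_i^2=-\lambda I,\qquad \sum_ie_iXe_i=\theta X,\qquad
 \sum_i|[e_i,X]|^2=4\kappa|X|^2,
\end{equation}
and that $D=\lambda N$ and $\kappa=(\lambda+\theta)/2$.

For symmetric operators $A=(A_{ij})$ and $A'$ on $\g$, define
\begin{align*}
 m(A)&=-\sum_{i,j}A_{ij}e_ie_j,\\
 \mathcal E(A,A')&=\sum_{i,j,k,l}A_{ij}A'_{kl}\re\tr(e_ie_ke_je_l),\\
 \mathcal R(A,A')&=\sum_{i,j,k,l}A_{ij}A'_{kl}\langle[e_i,e_k],[e_j,e_l]\rangle .
\end{align*}
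The matrix $m(A)$ is Hermitian, $\tr m(A)=\tr A$, and $m(\Id)=\lambda I$. Since $|[X,Y]|^2=2\tr(X^2Y^2)-2\tr(XYXY)$ on $\g$, bilinearity gives
\begin{equation}\label{eq:R}
 \mathcal R(A,A')=2\langle m(A),m(A')\rangle-2\mathcal E(A,A').
\end{equation}

To a unit vector $\nu\in\g$ we attach a matrix $Q$ and two symmetric operators $Z,J$ on $\g$:
\[
 Q=m(\nu\otimes\nu)=-\nu^2,\qquad ZX=-\Pi(\nu X\nu),\qquad JX=-[\nu,[\nu,X]].
\]
Then $\langle Z,A\rangle=\mathcal E(\nu\otimes\nu,A)$ and $\langle J,A\rangle=\mathcal R(\nu\otimes\nu,A)$. Moreover,
\begin{equation}\label{eq:QJ}
 \tr Q=1,\qquad \tr\nu^4=|Q|^2=|Q^\circ|^2+\frac1N,\qquad
 0\le J\le4\,\Id,\qquad\tr J=4\kappa .
\end{equation}

\begin{lemma}\label{lem:norms}
Put $\sigma=\lambda/2+1/4$, and let $m^*$ be the adjoint of $m$.
\begin{enumerate}
\item[(i)] $|\mathcal E(A,A')|\le|A|\,|A'|$.
\item[(ii)] $|m^*B|^2\le\sigma|B|^2$ for every traceless Hermitian $B$.
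\item[(iii)] $\tr Z=-\theta$, $\ |m(Z)|\le|Q|$, and $|Z|^2\le\lambda/N+|Q|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The array $a_{pqrs}=\sum_{i,j}A_{ij}(e_i)_{pq}(e_j)_{rs}$ has $\ell^2$ norm $|A|$. Since $\mathcal E(A,A')=\re\sum a_{pqrs}a'_{qrsp}$, the claim follows from Cauchy--Schwarz.

(ii) We have $(m^*B)X=\frac12\Pi(BX+XB)$, so
\[
 |m^*B|^2\le\frac14\sum_i|Be_i+e_iB|^2
 =\frac\lambda2|B|^2-\frac12\tr\Bigl(B\sum_ie_iBe_i\Bigr).
\]
For traceless $B$, \eqref{eq:fierz} gives $|\sum_ie_iBe_i|\le|B|/2$.

(iii) By \eqref{eq:casimir}, $\tr Z=\sum_i\tr(\nu e_i\nu e_i)=-\theta$. Next, $m(Z)=\sum_i\Pi(\nu e_i\nu)e_i$. For $\SO$ and $\Sp$ we have $\nu e_i\nu\in\g$, so $m(Z)=-\theta Q$. For $\SU$ the projection removes the trace, and $\sum_i\tr(\nu^2e_i)e_i=Q^\circ$ gives $m(Z)=-(Q+Q^\circ)/N$. Finally,
\[
 |Z|^2\le\sum_i|\nu e_i\nu|^2=-\tr\Bigl(\nu^2\sum_ie_i\nu^2e_i\Bigr).
\]
For $\SU$ this equals $1-|Q|^2/N\le\lambda/N$. For the other groups it equals $\frac12+\theta|Q|^2=\lambda/N+\theta|Q^\circ|^2$.
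\end{proof}

Part (iii) says that $Z$ is almost orthogonal to the range of $m^*$. A symmetric operator therefore controls three quantities at once: its trace, its image under $m$, and its pairing with $Z$. The next lemma makes this precise by completing a square in the trace-free part.

\begin{lemma}\label{lem:tensor}
Let $H$ be a symmetric operator on $\g$, and put $h=\tr H$ and $M=m(H)^\circ$. For every unit $\nu\in\g$ and $0\le\gamma\le3/2$,
\begin{equation}\label{eq:tensor}
 \sigma|H|^2\ge|M|^2+\gamma h\langle Z,H\rangle+(1-\gamma^2)\frac{h^2}{2N}
 -\frac4\lambda\bigl(|M|^2+h^2\tr\nu^4\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $H^0=H-(h/D)\Id$. Then $|H|^2=|H^0|^2+h^2/D$, and $m(H^0)=M$ because $D=\lambda N$. Put $\Theta=m^*M+\frac12\gamma hZ$. Lemma~\ref{lem:norms} gives
\begin{align*}
 2\langle H^0,\Theta\rangle&=2|M|^2+\gamma h\langle Z,H\rangle+\gamma\theta h^2/D,\\
 |\Theta|^2&\le\sigma|M|^2+\gamma|h|\,|M|\,|Q|+\tfrac14\gamma^2h^2\bigl(\lambda/N+|Q|^2\bigr).
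\end{align*}
From $|\sigma H^0-\Theta|^2\ge0$ we get $\sigma|H^0|^2\ge2\langle H^0,\Theta\rangle-|\Theta|^2/\sigma$. Using $\sigma\ge\lambda/2$, we obtain
\[
 \sigma|H|^2\ge|M|^2+\gamma h\langle Z,H\rangle+(1-\gamma^2)\frac{h^2}{2N}
 -\frac1\lambda\Bigl(\frac{\gamma h^2}{2N}+2\gamma|h|\,|M|\,|Q|+\frac{\gamma^2}2h^2|Q|^2\Bigr).
\]
Since $1/N\le|Q|^2$ and $\gamma\le3/2$, the last bracket is at most $\frac32|M|^2+(\frac34+\frac32+\frac98)h^2|Q|^2$.
\end{proof}

\section{Bochner identity and isoperimetric profile}\label{sec:bochner}

\subsection{Geometric preliminaries}

We identify tangent spaces of $G$ with $\g$ by left translation, and $[\cdot,\cdot]$ always denotes the matrix commutator. Every $\mathrm{Ad}$-invariant multilinear form on $\g$ defines a parallel tensor on $G$. The curvature tensor is
\begin{equation}\label{eq:curv}
 R(X,Y)W=-\tfrac14[[X,Y],W],
\end{equation}
and the Ricci curvature is $\kappa$ by \eqref{eq:casimir}.

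Let $\Sigma$ be a smooth hypersurface with unit normal $\nu$ and area measure $\mathrm dS$, divided by the volume of $G$. Its shape operator is $HX=\nabla_X\nu$ for tangent $X$. We set $H\nu=0$, so that $H$ is a symmetric operator on $\g$, and we put $h=\tr H$. For tangent $X,Y$, the Codazzi equation is
\begin{equation}\label{eq:codazzi}
 (\nabla_XH)Y-(\nabla_YH)X=R(X,Y)\nu .
\end{equation}
If $V$ is a vector field along $\Sigma$, not necessarily tangent, then $\dv V$ denotes the trace of $\nabla V$ over the tangent space of $\Sigma$. For $\eta\in C_c^\infty(\Sigma)$, the divergence theorem gives
\begin{equation}\label{eq:stokes}
 \int_\Sigma\eta\,\bigl(\dv V-h\langle V,\nu\rangle\bigr)\dd S=-\int_\Sigma\langle\nabla\eta,V\rangle\dd S .
\end{equation}

We use the following known facts about isoperimetric regions.
\begin{enumerate}
\item[(a)] For $0<v<1$ the infimum $I_G(v)$ is attained. Outside a closed set of Hausdorff dimension at most $D-8$, the boundary of a minimizer is a smooth hypersurface $\Sigma$ of area $I_G(v)$, and $h$ is constant for the outer normal~\cite{Mor03}. We call $\Sigma$ an \emph{isoperimetric hypersurface}, and write $\ES$ for the average over it.
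\item[(b)] There are $\eta_j\in C_c^\infty(\Sigma)$ with $0\le\eta_j\le1$, $\eta_j\to1$ almost everywhere, and $\int_\Sigma|\nabla\eta_j|^2\dd S\to0$~\cite{SZ99,MR02}.
\item[(c)] Move $\Sigma$ with normal speed $\eta_j$, and let $P_j$ be the perimeter as a function of the enclosed measure. Then $P_j$ is smooth near $v$, $P_j\ge I_G$, $P_j(v)=I_G(v)$, and~\cite{Bay04}
\begin{equation}\label{eq:second}
 P_j'(v)=h,\qquad
 P_j''(v)=\Bigl(\int_\Sigma\eta_j\dd S\Bigr)^{-2}\int_\Sigma\bigl(|\nabla\eta_j|^2-(\kappa+|H|^2)\eta_j^2\bigr)\dd S .
\end{equation}
\item[(d)] The profile $I_G$ is continuous and concave on $[0,1]$, is symmetric about $1/2$, and vanishes at the endpoints~\cite{Bay04}.
\end{enumerate}

\subsection{Curvature of isoperimetric hypersurfaces}

At each point of $\Sigma$ we form $Q,Z,J$ from the normal $\nu$ as in Section~\ref{sec:tensor}. The first identity below is the Bochner identity. The second converts its mixed term into a quartic term.

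\begin{proposition}\label{prop:bochner}
Let $\Sigma$ be an isoperimetric hypersurface with $H\in L^2(\Sigma)$. Then
\begin{align}
 \ES\Bigl(\mathcal R(H,H)-h\langle J,H\rangle+\langle J,H^2\rangle+\tfrac14|J|^2\Bigr)&=2\kappa^2,\label{eq:bochner}\\
 \ES\bigl(2\langle Q,m(H)\rangle+\langle Z,H\rangle\bigr)&=h\,\ES\tr\nu^4.\label{eq:cubic}
\end{align}
\end{proposition}

\begin{proof}
At a given point, choose the basis so that $e_D=\nu$ and $He_i=h_ie_i$. Define a vector field $V$ along $\Sigma$ by
\[
 \langle V,X\rangle=\sum_{j=1}^D\langle[X,e_j],[\nu,He_j]\rangle .
\]
It does not depend on the basis, and $\langle V,\nu\rangle=\langle J,H\rangle$. The tensor $\langle[\cdot,\cdot],[\cdot,\cdot]\rangle$ is parallel, so only $\nu$ and $H$ are differentiated:
\[
 \dv V=\sum_{i,j<D}h_ih_j|[e_i,e_j]|^2
 +\sum_{i<D}\sum_{j\le D}\langle[e_i,e_j],[\nu,(\nabla_{e_i}H)e_j]\rangle .
\]
The first sum is $\mathcal R(H,H)$. Differentiating $H\nu=0$ gives $(\nabla_{e_i}H)\nu=-H^2e_i$, so the terms with $j=D$ contribute $\langle J,H^2\rangle$. In the remaining terms we antisymmetrize in $i,j$. By \eqref{eq:codazzi} and \eqref{eq:curv}, their sum is
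\[
 \frac12\sum_{i,j<D}\langle[e_i,e_j],[\nu,R(e_i,e_j)\nu]\rangle
 =-\frac18\sum_{i,j<D}\langle[e_i,e_j],J[e_i,e_j]\rangle .
\]
By \eqref{eq:casimir}, $\sum_{i,j\le D}[e_i,e_j]\otimes[e_i,e_j]=4\kappa\,\Id$. The last sum, extended over all $i,j\le D$, is therefore $4\kappa\tr J=16\kappa^2$. The added terms, with $i=D$ or $j=D$, total $2|J|^2$. Hence
\[
 \dv V=\mathcal R(H,H)+\langle J,H^2\rangle-2\kappa^2+\tfrac14|J|^2 .
\]

For the second identity, define $\Psi$ by $\langle\Psi,X\rangle=\re\tr(\nu^3X)$. Then $\langle\Psi,\nu\rangle=\tr\nu^4$. The form $\re\tr(X_1X_2X_3X_4)$ is parallel, so
\[
 \dv\Psi=\sum_{i<D}h_i\bigl(2\tr(\nu^2e_i^2)+\tr(\nu e_i\nu e_i)\bigr)
 =2\langle Q,m(H)\rangle+\langle Z,H\rangle .
\]

Now apply \eqref{eq:stokes} to $V$ and $\Psi$ with $\eta=\eta_j$. Both fields belong to $L^2(\Sigma)$, so the right-hand sides tend to zero by~(b). The integrands on the left are bounded by a multiple of $1+|H|^2$. Dominated convergence gives \eqref{eq:bochner} and \eqref{eq:cubic}.
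\end{proof}

\begin{theorem}\label{thm:curvature}
Every isoperimetric hypersurface with $H\in L^2(\Sigma)$ satisfies
\begin{equation}\label{eq:curvature}
 \kappa+\ES|H|^2\ge\max\Bigl\{\lambda-C_0-\frac{4h^2}D,\ 0.85\lambda-C_0\Bigr\},
\end{equation}
where $C_0$ is a universal constant.
\end{theorem}

\begin{proof}
By enlarging $C_0$ we may assume that $\lambda$ is large. Put
\[
 M=m(H)^\circ,\qquad W=hQ^\circ,\qquad x=h\langle Z,H\rangle,\qquad p=h^2/N .
\]
By \eqref{eq:QJ},
\[
 |m(H)|^2=|M|^2+p,\qquad h\langle Q,m(H)\rangle=\langle M,W\rangle+p,\qquad h^2\tr\nu^4=|W|^2+p .
\]
Inserting these into \eqref{eq:R}, we see that $p$ cancels in the leading part of the Bochner identity:
\[
 \mathcal R(H,H)-h\langle J,H\rangle=2\bigl(|M|^2-\langle M,W\rangle+x\bigr)-2\mathcal E(H,H).
\]
Lemma~\ref{lem:norms}(i) and \eqref{eq:QJ} give $|\mathcal E(H,H)|\le|H|^2$, $\langle J,H^2\rangle\le4|H|^2$ and $|J|^2\le16\kappa$. Thus \eqref{eq:bochner} implies
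\begin{equation}\label{eq:A}
 \ES\bigl(|M|^2-\langle M,W\rangle+x\bigr)\ge\kappa^2-2\kappa-3\,\ES|H|^2 .
\end{equation}
Multiplying \eqref{eq:cubic} by the constant $h$ gives
\begin{equation}\label{eq:B}
 \ES\bigl(2\langle M,W\rangle+x-|W|^2+p\bigr)=0 .
\end{equation}

Let $b,d\in[0,1]$, and apply Lemma~\ref{lem:tensor} with $\gamma=b+d/2$. This choice matches the coefficient of $x$, so that \eqref{eq:tensor} reads
\[
 \sigma|H|^2\ge b\bigl(|M|^2-\langle M,W\rangle+x\bigr)
 +\frac d2\bigl(2\langle M,W\rangle+x-|W|^2+p\bigr)+\mathcal Q,
\]
where
\[
 \mathcal Q=(1-b)|M|^2+(b-d)\langle M,W\rangle+\frac d2|W|^2+\frac{1-d-\gamma^2}2\,p
 -\frac4\lambda\bigl(|M|^2+|W|^2+p\bigr).
\]
Averaging over $\Sigma$ and using \eqref{eq:A} and \eqref{eq:B}, we obtain
\begin{equation}\label{eq:master}
 (\sigma+3b)\,\ES|H|^2\ge b(\kappa^2-2\kappa)+\ES\mathcal Q .
\end{equation}
Recall that $\sigma$ and $\kappa$ both lie within $1/4$ of $\lambda/2$.

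First take $b=d=1-4/\lambda$. The terms in $|M|^2$ and $\langle M,W\rangle$ vanish. For $\lambda\ge12$, the coefficient of $|W|^2$ is nonnegative and that of $p$ is at least $-9/8-2/\lambda\ge-2$. So $\mathcal Q\ge-2p$, and \eqref{eq:master} gives
\[
 \ES|H|^2\ge\frac\lambda2-C-\frac{4h^2}{\lambda N}.
\]
This is the first bound in \eqref{eq:curvature}.

Next take $b=0.7$ and $d=0.287$, so that $\gamma=0.8435$. Then
\[
 (b-d)^2=0.170569<0.1722=2d(1-b),\qquad \gamma^2<0.712<1-d .
\]
The first four terms of $\mathcal Q$ are thus at least $c(|M|^2+|W|^2+p)$, and $\mathcal Q\ge0$ for large $\lambda$. Now \eqref{eq:master} gives $\ES|H|^2\ge0.35\lambda-C$, which is the second bound.
\end{proof}

\subsection{Comparison with the Gaussian profile}

The passage from second variation to the profile follows Bavard--Pansu~\cite{BP86} and Bayle~\cite{Bay04}. The Gaussian profile satisfies $I_\gamma'(\Phi(z))=-z$ and $I_\gamma I_\gamma''=-1$.

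\begin{proof}[Proof of \eqref{eq:lower} and Theorem~\ref{thm:uniform}]
Let $a>0$, and suppose that $I_G-aI_\gamma$ takes a negative value. By (d), it attains a negative minimum at some $v_1=\Phi(z_1)\in(0,1)$. Let $\Sigma$ be an isoperimetric hypersurface for $v_1$. By (c), each $P_j-aI_\gamma$ has a local minimum at $v_1$. Hence $h=-az_1$ and $P_j''(v_1)\ge-a/I_\gamma(v_1)$. Letting $j\to\infty$ in \eqref{eq:second} and using Fatou's lemma, we find that $H\in L^2(\Sigma)$ and
\begin{equation}\label{eq:touch}
 \kappa+\ES|H|^2\le a\,\frac{I_G(v_1)}{I_\gamma(v_1)}<a^2 .
\end{equation}

For $a^2=K=0.85\lambda-C_0$, this contradicts Theorem~\ref{thm:curvature}. Therefore $I_G\ge\sqrt K\,I_\gamma$. A Gaussian isoperimetric inequality with constant $\sqrt K$ implies the logarithmic Sobolev inequality \eqref{eq:LSI} with constant $K$; see~\cite{BM00,BL96}. This proves Theorem~\ref{thm:uniform}.

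To prove \eqref{eq:lower}, fix $z$ and put
\[
 y=\sqrt{z^2+2\log N},\qquad a^2=\lambda-C_0-\frac{4\lambda y^2}{D}.
\]
If the second expression is not positive, then \eqref{eq:lower} is trivial for large $C$. Otherwise $0<a\le\sqrt\lambda$. At a negative minimum of $I_G-aI_\gamma$ we have $h^2\le\lambda z_1^2$, so \eqref{eq:touch} and \eqref{eq:curvature} force $|z_1|>y$. The minimum is therefore at least $-a\varphi(y)=-a\varphi(z)/N$. Whether or not a negative minimum occurs, we conclude that
\[
 I_G(\Phi(z))\ge a\Bigl(1-\frac1N\Bigr)\varphi(z)
 \ge\Bigl(1-\frac{C_0}\lambda-\frac{4y^2}D-\frac1N\Bigr)\sqrt\lambda\,\varphi(z).
\]
Since $\lambda\ge cN$ and $D\ge cN^2$, this is \eqref{eq:lower}.
\end{proof}

\subsection{Level sets of the trace}

Write $\E$ for Haar expectation and let $u(U)=\re\tr U$. This is an eigenfunction with eigenvalue $\lambda$. By orthogonality of characters, $\E u^2=1/2$ for $\SU$ and $\E u^2=1$ otherwise. Put
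\[
 T=\frac u{(\E u^2)^{1/2}},\qquad L=\frac{|\nabla T|}{\sqrt\lambda}.
\]
The law of $T$ has no atoms, because $T$ is real analytic and nonconstant. Integration by parts gives, for Lipschitz $g$,
\begin{equation}\label{eq:stein}
 \E\,Tg(T)=\E\,L^2g'(T).
\end{equation}
The asymptotic normality of $T$ is classical~\cite{DS94}. We need a quantitative form, which we obtain by Stein's method, as in~\cite{Mec08}. Let $\xi$ be a standard Gaussian variable.

\begin{lemma}\label{lem:trace}
The function $L$ is bounded by $2$ and is $C/\sqrt N$-Lipschitz. For $0<\varepsilon\le1/2$,
\[
 \beta:=\mu\{|L-1|>\varepsilon\}\le Ce^{-cN^2\varepsilon^2}.
\]
For all $\rho\in\mathbb R$ and all Borel sets $A\subset G$,
\begin{gather}
 \E((1-\varepsilon)\xi-\rho)_+-\beta\le\E(T-\rho)_+\le\E((1+\varepsilon)\xi-\rho)_++4\beta,\label{eq:hinge}\\
 \E\,T\one_A\le(1+\varepsilon)I_\gamma(\mu(A))+4\beta.\label{eq:level}
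\end{gather}
\end{lemma}

\begin{proof}
The function $|\nabla u|(U)=|\Pi(U^*)|$ is $1$-Lipschitz and at most $\sqrt N$. This gives the first assertion. By \eqref{eq:stein}, $\E L^2=1$. The Poincar\'e inequality gives $\operatorname{Var}L\le C/N^2$, so $|\E L-1|\le C/N^2$. The bound on $\beta$ now follows from the Ricci curvature estimate $\mu\{|F-\E F|>t\}\le2e^{-\kappa t^2/2}$ for $1$-Lipschitz $F$~\cite[Chapter~5]{Mec19}.

For $s\ge1/2$, the Stein equation $xg(x)-s^2g'(x)=(x-\rho)_+-\E(s\xi-\rho)_+$ has the Ornstein--Uhlenbeck solution
\[
 g(x)=\int_0^\infty e^{-t}\,\Phi\Bigl(\frac{e^{-t}x-\rho}{s\sqrt{1-e^{-2t}}}\Bigr)\dd t,
 \qquad 0\le g'\le\frac1{s\sqrt{2\pi}}\le1 .
\]
Hence \eqref{eq:stein} yields
\[
 \E(T-\rho)_+-\E(s\xi-\rho)_+=\E\,(L^2-s^2)g'(T).
\]
Taking $s=1\pm\varepsilon$ proves \eqref{eq:hinge}. Finally, $\E\,T\one_A\le\E(T-\rho)_++\rho\mu(A)$ for every $\rho$. When $0<\mu(A)<1$, the choice $\rho=-(1+\varepsilon)\Phi^{-1}(\mu(A))$ gives \eqref{eq:level}. The other cases are trivial.
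\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
By symmetry we may assume $v=\Phi(z)\le1/2$. Put $\varepsilon=C_1(|z|+\sqrt{\log N})/N$. Since $v\ge ce^{-z^2}$, a large universal $C_1$ ensures that $\beta\le\varepsilon^2v$. The hypothesis on $z$ lets us assume $\varepsilon\le1/10$.

Choose $s_0<s_1$ with $\mu\{T>s_0\}=(1+\varepsilon)v$ and $\mu\{T>s_1\}=v$. The slab $S=\{s_0<T\le s_1\}$ has measure $\varepsilon v$. The coarea formula, and \eqref{eq:stein} with $g'=\one_{(s_0,s_1)}$, give
\begin{align*}
 \int_{s_0}^{s_1}\Per\{T>s\}\dd s&=\sqrt\lambda\,\E\,L\one_S\le\sqrt\lambda\,(1+3\varepsilon)\,\varepsilon v,\\
 \int_{s_0}^{s_1}\E\,T\one_{\{T>s\}}\dd s&=\E\,L^2\one_S\ge(1-\varepsilon)^3\,\varepsilon v .
\end{align*}
So some $s\in[s_0,s_1]$ satisfies $\Per\{T>s\}\le(1+C\varepsilon)\sqrt\lambda\,\E\,T\one_{\{T>s\}}$. Let $w=\mu\{T>s\}\in[v,(1+\varepsilon)v]$. As $I_\gamma(w)\ge cv$, inequality \eqref{eq:level} gives
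\[
 I_G(w)\le\Per\{T>s\}\le(1+C\varepsilon)\sqrt\lambda\,I_\gamma(w).
\]
Concavity of the two profiles gives $I_G(w)\ge\frac{1-w}{1-v}I_G(v)\ge(1-\varepsilon)I_G(v)$ and $I_\gamma(w)\le(1+\varepsilon)I_\gamma(v)$. This proves \eqref{eq:upper} and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Applications to concentration of measure}\label{sec:applications}

Integrating the isoperimetric inequalities gives deviation bounds for functions that are Lipschitz in the geodesic distance. This class includes the functions that are Lipschitz in the Hilbert--Schmidt norm, with the same constant. The diameter of $G$ has order $\sqrt N$, so the sharp statement below covers all deviations that are small compared with the diameter.

\begin{theorem}[Sharp concentration]\label{thm:concentration}
Let $F:G\to\mathbb R$ be $1$-Lipschitz with median $m_F$. For $t>0$ and $\delta=C(1+t^2)/N$,
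\begin{equation}\label{eq:conc}
 \mu\{F\ge m_F+t\}\le\Phi\bigl(-(1-\delta)\sqrt\lambda\,t\bigr).
\end{equation}
With $K>0$ as in Theorem~\ref{thm:uniform}, we also have $\mu\{F\ge m_F+t\}\le\Phi(-\sqrt K\,t)$ for every $t>0$.

The constant $\lambda$ in \eqref{eq:conc} is optimal. There are $1$-Lipschitz functions $F_N$ with median zero such that $\sqrt\lambda F_N$ converges in law to $\xi$, and
\begin{equation}\label{eq:sharp}
 \mu\{F_N\ge t\}=\exp\bigl(-(1+o(1))\lambda t^2/2\bigr)
 \qquad\text{when }Nt^2\to\infty\text{ and }t^2/N\to0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $A_r$ be the open $r$-neighborhood of $\{F\le m_F\}$, and put $a(r)=\Phi^{-1}(\mu(A_r))$. This function is nonnegative and nondecreasing. If $a(t)\ge\sqrt\lambda\,t$, then \eqref{eq:conc} holds, since $\{F\ge m_F+t\}$ is disjoint from $A_t$. Otherwise $a(r)^2\le\lambda t^2$ on $(0,t]$. The lower Minkowski content of $A_r$ is at least $I_G(\mu(A_r))$, so \eqref{eq:lower} gives $a'\ge(1-\delta)\sqrt\lambda$ almost everywhere on $(0,t)$. Integrating proves \eqref{eq:conc}. The same argument with Theorem~\ref{thm:uniform} gives the second bound.

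For optimality, let $m_T$ be the median of $T$, so that $|m_T|\le\sqrt2$ by Chebyshev's inequality. Define the signed distance
\[
 F_N(U)=\operatorname{dist}(U,\{T\le m_T\})-\operatorname{dist}(U,\{T\ge m_T\}).
\]
It is $1$-Lipschitz with median zero. If $L(U)\le1+\varepsilon$, then Lemma~\ref{lem:trace} gives $L\le1+\varepsilon+Ct/\sqrt N$ on the ball of radius $t$ about $U$. Consequently,
\begin{equation}\label{eq:tail}
 \mu\{F_N\ge t\}\ge\mu\{T>\rho\}-\beta,\qquad
 \rho=m_T+\bigl(1+\varepsilon+Ct/\sqrt N\bigr)\sqrt\lambda\,t .
\end{equation}

First let $t=\tau/\sqrt\lambda$ with $\tau>0$ fixed, and take $\varepsilon=N^{-1/2}$. By \eqref{eq:hinge}, $T$ converges in law to $\xi$, so $m_T\to0$ and $\rho\to\tau$. Together, \eqref{eq:tail} and \eqref{eq:conc} show that $\mu\{\sqrt\lambda F_N\ge\tau\}\to\Phi(-\tau)$. The lower tail is treated in the same way.

In the regime of \eqref{eq:sharp}, choose $\varepsilon\to0$ with $N\varepsilon/(\sqrt\lambda\,t)\to\infty$. Then $\rho\sim\sqrt\lambda\,t\to\infty$, and eventually $\beta\le e^{-\rho^2}$. Put $w=\mu\{T>\rho\}$. Combining \eqref{eq:hinge} and \eqref{eq:level} gives
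\[
 \E((1-\varepsilon)\xi-\rho)_+\le\E\,T\one_{\{T>\rho\}}+\beta\le(1+\varepsilon)I_\gamma(w)+5\beta .
\]
The left side is $e^{-(1+o(1))\rho^2/2}$. Also $w\to0$, so $I_\gamma(w)=w^{1+o(1)}$. Hence $w\ge e^{-(1+o(1))\rho^2/2}$. Now \eqref{eq:tail} and \eqref{eq:conc} prove \eqref{eq:sharp}.
\end{proof}

On $\SO(N)$, the Ricci curvature bound of~\cite{GM83} gives the tail $e^{-(N-2)t^2/8}$. Theorem~\ref{thm:concentration} replaces it by $e^{-(1-o(1))Nt^2/4}$ for $t=o(\sqrt N)$.

\begin{example}[Cheeger constant and observable diameter]
By concavity of the profile, the Cheeger constant $\inf_{v\le1/2}I_G(v)/v$ equals $2I_G(1/2)$. Theorem~\ref{thm:main} shows that it is
\[
 \Bigl(1+O\Bigl(\frac{\sqrt{\log N}}N\Bigr)\Bigr)\sqrt{\frac{2\lambda}\pi}.
\]
For $\SO(N)$ this is asymptotic to $\sqrt{N/\pi}$.

Fix $0<\alpha<1$. Gromov's observable diameter~\cite{Gro99} is the supremum, over $1$-Lipschitz $F$, of the length of a shortest interval that contains $F$ with probability at least $1-\alpha$. Applying \eqref{eq:conc} to $F$ and $-F$ bounds it from above, and the Gaussian limit of $\sqrt\lambda F_N$ gives the matching lower bound. Thus
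\[
 \operatorname{ObsDiam}(G;-\alpha)=(1+o(1))\,\frac{2\,\Phi^{-1}(1-\alpha/2)}{\sqrt\lambda}.
\]
\end{example}

\begin{thebibliography}{99}

\bibitem{BE85} D.~Bakry and M.~\'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{BL96} D.~Bakry and M.~Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. \textbf{123} (1996), 259--281.

\bibitem{BM00} F.~Barthe and B.~Maurey, \emph{Some remarks on isoperimetry of Gaussian type}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000), 419--434.

\bibitem{BP86} C.~Bavard and P.~Pansu, \emph{Sur le volume minimal de $\mathbf R^2$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986), 479--490.

\bibitem{Bay04} V.~Bayle, \emph{A differential inequality for the isoperimetric profile}, Int. Math. Res. Not. (2004), no.~7, 311--342.

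\bibitem{BV91} M.-F.~Bidaut-V\'eron and L.~V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. \textbf{106} (1991), 489--539.

\bibitem{DS94} P.~Diaconis and M.~Shahshahani, \emph{On the eigenvalues of random matrices}, J. Appl. Probab. \textbf{31A} (1994), 49--62.

\bibitem{GZ26} L.~Gao and L.~Zhao, \emph{Sharp modified logarithmic Sobolev inequality for matrix-valued functions on spheres}, arXiv preprint, November 2026.

\bibitem{Gro99} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progr. Math. 152, Birkh\"auser, 1999.

\bibitem{GM83} M.~Gromov and V.~D.~Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983), 843--854.

\bibitem{Mat62} Y.~Matsushima, \emph{On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces}, Ann. of Math. (2) \textbf{75} (1962), 312--330.

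\bibitem{Mec08} E.~Meckes, \emph{Linear functions on the classical matrix groups}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5355--5366.

\bibitem{Mec19} E.~Meckes, \emph{The random matrix theory of the classical compact groups}, Cambridge Tracts in Math. 218, Cambridge University Press, 2019.

\bibitem{MSY93} N.~Mok, Y.-T.~Siu and S.-K.~Yeung, \emph{Geometric superrigidity}, Invent. Math. \textbf{113} (1993), 57--83.

\bibitem{Mor03} F.~Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003), 5041--5052.

\bibitem{MR02} F.~Morgan and M.~Ritor\'e, \emph{Isoperimetric regions in cones}, Trans. Amer. Math. Soc. \textbf{354} (2002), 2327--2339.

\bibitem{RR92} M.~Ritor\'e and A.~Ros, \emph{Stable constant mean curvature tori and the isoperimetric problem in three space forms}, Comment. Math. Helv. \textbf{67} (1992), 293--305.

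\bibitem{Rot86} O.~S.~Rothaus, \emph{Hypercontractivity and the Bakry--Emery criterion for compact Lie groups}, J. Funct. Anal. \textbf{65} (1986), 358--367.

\bibitem{ST18} T.~Shioya and A.~Takatsu, \emph{High-dimensional metric-measure limit of Stiefel and flag manifolds}, Math. Z. \textbf{290} (2018), 873--907.

\bibitem{SZ99} P.~Sternberg and K.~Zumbrun, \emph{On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint}, Comm. Anal. Geom. \textbf{7} (1999), 199--220.

\end{thebibliography}

\end{document}
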